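\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}

\title{Strong Convergence for Log-Concave Multi-Matrix Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sequence of tuples of random matrices converges strongly if the operator norm of every polynomial in the matrices converges to the value predicted by the limiting moments. For matrices that interact through a density $e^{-N\Tr V}$, this has been known when $V$ is close to quadratic or satisfies an operator form of uniform convexity. We prove it for every confining polynomial $V$ such that $\Tr V$ is convex. More generally, we show that convergence of moments implies strong convergence for all log-concave ensembles that are invariant under unitary conjugation, with no assumption of smoothness or uniform convexity. Both results follow from a dimension-free inequality: a constant fraction of the eigenvalues of a Lipschitz equivariant matrix valued function lie near the largest one. The proof applies matrix valued Poincar\'e inequalities to spectral cutoffs and compares their variances, by a doubling argument, after Gaussian noise has been added. When the convexity is not uniform, we use the recent proof of the Kannan--Lov\'asz--Simonovits conjecture.
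\end{abstract}

\section{Introduction}

The limiting moments of a random matrix locate all but a vanishing fraction of its eigenvalues. They do not determine its norm, since a single outlier has no effect on them. Haagerup and Thorbj{\o}rnsen \cite{HT05} showed that polynomials in independent GUE matrices have no outliers. This property is now called strong convergence, and it has many applications to random graphs, spectral geometry and operator algebras. It has been established for Wigner matrices \cite{And13}, Haar unitaries \cite{CM14}, random permutations \cite{BC19} and many Gaussian models \cite{BBvH23}; see \cite{CGvH24} for further references. The proofs rely on independence or on explicit formulas for moments.

Neither tool is available when the matrices interact. The standard interacting ensembles are the multi-matrix models, which have density proportional to $e^{-N\Tr V(x_1,\dots,x_r)}$ for a noncommutative polynomial $V$. They arise in the enumeration of maps and as models for free Gibbs laws. The usual hypothesis under which their moments converge is uniform convexity of $\Tr V$ \cite{GMS06,Jek20}. Strong convergence was proved by Guionnet and Shlyakhtenko \cite{GS09} under a more restrictive hypothesis, in which the convexity inequality must hold between operators and not only between their traces. To our knowledge it has remained open whether convexity of $\Tr V$ suffices. The difficulty is that convexity controls Hilbert--Schmidt distances, in which an outlier is negligible. In this paper we show that it does suffice.

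Our starting point is an idea of Kathuria \cite{Kat20}, found independently by Aoun, Banna and Youssef \cite{ABY20}. One lifts a Poincar\'e inequality to matrix valued functions, applies it to a nonlinear function of the random matrix, and iterates the resulting comparison of variances. A spectral gap, which is a Hilbert space estimate, then controls an operator norm. The iteration goes back to \cite{AS94} in the scalar case, and the lifting is now known to be automatic \cite{GKS21,HuT21}. These arguments lose a factor $\log N$ in the norm, whereas strong convergence allows us to lose only a factor $1+o(1)$. We make two changes. First, we replace the matrix exponential by a spectral cutoff at a well chosen scale, which removes the logarithm. Second, we run the iteration on conditional expectations given a noisy copy of the matrices. Log-concavity and unitary invariance then remove the remaining constant factor.

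We now define the objects we study. Let $\HH_N$ be the space of $N\times N$ Hermitian matrices and let $\tr=\frac1N\Tr$. We write $\|A\|$ for the operator norm and $|A|=(\Tr A^*A)^{1/2}$, and we give $\HH_N^r$ the Euclidean norm $|x|^2=\sum_i|x_i|^2$. A \emph{log-concave ensemble} is a random tuple $X=(X_1,\dots,X_r)\in\HH_N^r$ that has a log-concave density and has the same law as $UXU^*=(UX_1U^*,\dots,UX_rU^*)$ for every unitary $U$. A sequence $X^N$ of random tuples \emph{converges weakly} if $\tr P(X^N)$ converges in probability to a constant $\tau(P)$ for every noncommutative polynomial $P$. It \emph{converges strongly} if in addition, in probability,
\[
 \|P(X^N)\|\longrightarrow\|P\|_\tau:=\lim_{p\to\infty}\tau\big((P^*P)^p\big)^{1/2p}<\infty
 \qquad\text{for every }P.
\]
Here $\|P\|_\tau$ is the norm of $P$ in the GNS representation of $\tau$.

\begin{theorem}\label{thm:convex}
Let $V$ be a self-adjoint noncommutative polynomial in $r$ variables. Suppose that for every $N$ the function $\Tr V$ is convex on $\HH_N^r$ and satisfies $\tr V(x)\ge c_0\sum_i\tr x_i^2-c_1$, where $c_0,c_1>0$ do not depend on $N$. If $X^N$ has density proportional to $e^{-N\Tr V}$, then $X^N$ converges strongly.
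\end{theorem}

The form of the density is needed only for weak convergence. The absence of outliers is a general property of log-concave ensembles, including those with hard constraints or with potentials that depend on $N$.

\begin{theorem}\label{thm:lc}
Every weakly convergent sequence of log-concave ensembles $X^N\in\HH_N^r$ converges strongly.
\end{theorem}

We deduce this from an inequality that holds in every dimension. Call a log-concave ensemble \emph{normalized} if $\E X=0$ and its covariance operator on $\HH_N^r$ is at most $\frac1N\mathrm{Id}$. Independent GUE matrices satisfy this with equality. A matrix valued function $F$ on $\HH_N^r$ is \emph{equivariant} if $F(UxU^*)=UF(x)U^*$ for all unitary $U$, and it is \emph{$L$-Lipschitz} if $|F(x)-F(y)|\le L|x-y|$.

\begin{theorem}\label{thm:edge}
Let $X$ be a normalized log-concave ensemble and let $F:\HH_N^r\to\HH_N$ be equivariant and $L$-Lipschitz, with $L>0$. Let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of $F(X)$. Then for all $0<\varepsilon\le1$ and $p\ge1$,
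\begin{gather}
 \#\{k:\ \E\lambda_k>\E\lambda_1-\varepsilon L\}\ \ge\ e^{-C/\varepsilon^4}N,\label{eq:count}\\
 \E\|F(X)\|\ \le\ \big(1+Cp^{-1/5}\big)\big(\E\tr (F(X)^2)^{p/2}\big)^{1/p}+Lp^{-1/5},\label{eq:moment}
\end{gather}
where $C$ depends only on $r$.
\end{theorem}

For a general random matrix one needs $p\gtrsim\log N$ to recover the norm from a moment. In \eqref{eq:moment} a large constant $p$ is enough. We compare our results with \cite{GS09} in Section~\ref{sec:compare}.

It remains to fix some notation. Constants denoted by $C$ depend only on $r$ unless we say otherwise. Let $(T_a)_{a\le N^2}$ be an orthonormal basis of $\HH_N$. For every complex matrix $A$,
\begin{equation}\label{eq:basis}
 \sum_a\Tr(T_aA)\,T_a=A,\qquad \sum_aT_aAT_a=(\Tr A)\,I.
\end{equation}
We use the coordinates $x_{ia}=\Tr(T_ax_i)$ on $\HH_N^r$, with partial derivatives $\partial_{ia}$. For a locally Lipschitz function $\Phi$ with values in the complex $N\times N$ matrices, its norm and Dirichlet form with respect to the law of $X$ are
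\[
 \|\Phi\|_2^2=\E\tr\Phi^*\Phi,\qquad
 \cE(\Phi)=\frac1N\,\E\sum_{i,a}\tr(\partial_{ia}\Phi)^*(\partial_{ia}\Phi).
\]
We use freely that an $L$-Lipschitz function on $\mathbb R$ acts on $\HH_N$ as an $L$-Lipschitz map.

\section{Matrix Valued Poincar\'e Inequality for Log-Concave Ensembles}

In this section we show that a sparse edge of the spectrum produces a function of low rank and small Dirichlet form. The matrix valued Poincar\'e inequality then bounds the norms $\|X_i\|$ by a constant. The scalar input is the solution of the Kannan--Lov\'asz--Simonovits (KLS) conjecture, which we state in our scaling.

\begin{fact}[\cite{BKL26}; see also \cite{BK26}]\label{fact:kls}
There is a universal constant $\kappa\ge1$ with the following property. If $X$ has a log-concave density on a Euclidean space and $\Cov(X)\preceq\frac sN\mathrm{Id}$, then $\Var g(X)\le\frac{\kappa s}N\E|\nabla g(X)|^2$ for every locally Lipschitz $g$.
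\end{fact}

Let $X$ be a normalized log-concave ensemble. A Poincar\'e inequality implies exponential concentration (see \cite{HuT21} for these constants), so every $1$-Lipschitz real function $g$ satisfies
\begin{equation}\label{eq:conc}
 \Pr\big[|g(X)-\E g(X)|\ge u\big]\le6e^{-u\sqrt{N/\kappa}}.
\end{equation}

\begin{proposition}\label{prop:mpi}
Every equivariant Lipschitz function $\Phi$ satisfies $\|\Phi\|_2^2\le|\E\tr\Phi|^2+\kappa\,\cE(\Phi)$.
\end{proposition}

\begin{proof}
Apply Fact~\ref{fact:kls} to the real and imaginary parts of the coordinates of $\Phi v$, for each vector $v$. This gives
\[
 \E(\Phi-\E\Phi)^*(\Phi-\E\Phi)\preceq\frac\kappa N\,\E\sum_{i,a}(\partial_{ia}\Phi)^*(\partial_{ia}\Phi).
\]
The matrix $\E\Phi$ commutes with every unitary, so it equals $(\E\tr\Phi)I$. Now take traces.
\end{proof}

The next lemma constructs the functions to which we apply such inequalities. The cutoff may have to be very steep, but its Dirichlet form does not reflect this, because few eigenvalues lie close to it. The choice of scale is in the spirit of De Giorgi's level set method.

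\begin{lemma}[Spectral cutoffs]\label{lem:cut}
There are universal constants $N_0$ and $C$ with the following property. Let $F:\HH_N^r\to\HH_N$ be equivariant and $1$-Lipschitz, let $N\ge N_0$ and $h\ge N^{-1/12}$, and put
\[
 \delta=\tfrac1N\#\{k:\E\lambda_k>\E\lambda_1-h\},
\]
where $\lambda_1\ge\dots\ge\lambda_N$ are the eigenvalues of $F(X)$. Then there is an equivariant Lipschitz function $\psi$ with $0\preceq\psi\preceq I$ and
\[
 \|\psi\|_2^2\ge\frac1{2N},\qquad \E(\tr\psi)^2\le C\delta\,\|\psi\|_2^2,\qquad \cE(\psi)\le\frac C{h^2}\,\|\psi\|_2^2 .
\]
\end{lemma}

\begin{proof}
Write $\lambda=\E\lambda_1$. For $s\ge0$ let $h_s=4^{-s}h$ and $n_s=\#\{k:\E\lambda_k>\lambda-h_s\}$. Since $n_s\ge1$ for all $s$, there is a least $j\ge0$ with $n_{j+1}>n_j/64$. Then
\begin{equation}\label{eq:ns}
 n_s\le64^{-s}\delta N\qquad(0\le s\le j).
\end{equation}
In particular $4^j\le N^{1/3}$, and $h_j\ge hN^{-1/3}\ge N^{-5/12}$. Let $\Omega$ be the event that $|\lambda_k-\E\lambda_k|\le h_j/8$ for all $k$. Each $\lambda_k$ is a $1$-Lipschitz function of $X$, so \eqref{eq:conc} gives $\Pr[\Omega^c]\le N^{-3}$ for $N\ge N_0$.

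Choose a nondecreasing $C^1$ function $f$ that equals $0$ on $(-\infty,\lambda-\frac34h_j]$, equals $1$ on $[\lambda-\frac12h_j,\infty)$ and has $f'\le8/h_j$. Let $\psi=f(F)$. On $\Omega$ we have $f(\lambda_k)=1$ for $k\le n_{j+1}$ and $f(\lambda_k)=0$ for $k>n_j$. Hence
\begin{equation}\label{eq:mass}
 \|\psi\|_2^2\ge\frac{n_{j+1}}{2N}\ge\frac{n_j}{128N},\qquad
 \E(\tr\psi)^2\le\frac{n_j^2}{N^2}+N^{-3}\le2\delta\,\frac{n_j}N .
\end{equation}
This proves the first two claims.

For the third, let $u_k$ be orthonormal eigenvectors of $F$, and let $f[\lambda_k,\lambda_l]$ be the divided difference of $f$, read as a derivative when $\lambda_k=\lambda_l$. At a point where $F$ is differentiable, the chain rule for matrix functions gives
\[
 \langle u_k,(\partial_{ia}\psi)u_l\rangle=f[\lambda_k,\lambda_l]\,\langle u_k,(\partial_{ia}F)u_l\rangle .
\]
The differential of $F$ is a contraction, and so is its complexification. Thus $\sum_{i,a}|\langle u_k,(\partial_{ia}F)u_l\rangle|^2\le1$, and
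\[
 \cE(\psi)\le\frac1{N^2}\,\E\sum_{k,l}f[\lambda_k,\lambda_l]^2 .
\]
Every divided difference is at most $8/h_j$, so $\Omega^c$ contributes at most $64N^{-3}h_j^{-2}\le64/(Nh^2)$.

On $\Omega$ only pairs with $\min(k,l)\le n_j$ contribute. Fix $k\le n_j$, set $n_{-1}=N$, and suppose that $n_s<l\le n_{s-1}$ for some $0\le s\le j$. Then $\lambda_l\le\lambda-\frac78h_s$. The divided difference vanishes unless $f(\lambda_k)>0$, and in that case $\lambda_k>\lambda-\frac34h_s$. So $f[\lambda_k,\lambda_l]\le8/h_s$. By \eqref{eq:ns},
\[
 \sum_lf[\lambda_k,\lambda_l]^2\le64\Big(\frac{n_j}{h_j^2}+\sum_{s=0}^j\frac{n_{s-1}}{h_s^2}\Big)
 \le\frac{64N}{h^2}\Big(2+16\sum_{s\ge0}4^{-s}\Big).
\]
Summing over $k\le n_j$ and using symmetry gives $\cE(\psi)\le Cn_j/(Nh^2)$. Together with \eqref{eq:mass} this proves the third claim.
\end{proof}

\begin{proposition}\label{prop:bounded}
There is a universal constant $K_0$ such that every normalized log-concave ensemble satisfies
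$\Pr[\|X_i\|\ge K_0+u]\le12e^{-u\sqrt{N/\kappa}}$ for all $i$ and all $u>0$.
\end{proposition}

\begin{proof}
By \eqref{eq:conc} it suffices to bound $\E\lambda_1$ for $F(x)=\pm x_i$. We have $\sum_k(\E\lambda_k)^2\le\E|X_i|^2\le N$, which settles the case $N<N_0$. Let $N\ge N_0$ and suppose that $\E\lambda_1\ge2h$ with $h\ge1$. Every index counted by $\delta$ in Lemma~\ref{lem:cut} has $\E\lambda_k>h$, so $\delta\le h^{-2}$. Proposition~\ref{prop:mpi}, applied to the function $\psi$ of that lemma, gives $1\le C(1+\kappa)h^{-2}$. Hence $h$ is bounded by a universal constant.
\end{proof}

\section{Strong Convergence from Matrix Valued Poincar\'e Inequalities}

Proposition~\ref{prop:mpi} says that an equivariant function $\psi\succeq0$ with $\cE(\psi)\le R\|\psi\|_2^2$ cannot have low rank, provided that $R<1/\kappa$. To exclude outliers at distance $\varepsilon$ we need the same conclusion for $R$ of order $\varepsilon^{-2}$. We first prove it for every $R$, and then deduce the theorems of the introduction.

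\subsection{A Nash inequality for equivariant functions}

For the next three statements, assume that $X$ is a log-concave ensemble such that
\begin{equation}\label{eq:setup}
 \max_i\|X_i\|\le K\ \text{ almost surely},\qquad
 \E\Big(\sum_i\Tr A_iX_i\Big)^2\le\frac2N|A|^2\ \text{ for all }A\in\HH_N^r,
\end{equation}
where $K=K_0+1$. Let $G$ be an independent GUE tuple, so that its coordinates $G_{ia}$ are independent centered Gaussians of variance $1/N$. For $t>0$ put $Y=X+\sqrt t\,G$ and
\[
 Q_tf(y)=\E[f(X)\mid Y=y]=\frac{\E\,f(X)e^{-N|y-X|^2/2t}}{\E\,e^{-N|y-X|^2/2t}},\qquad m_i(y)=\E[X_i\mid Y=y].
\]
If $f$ is bounded on the support of $X$, then $Q_tf$ is smooth and all its derivatives are bounded. If $f$ is equivariant, then so is $Q_tf$. Differentiating the formula gives
\begin{equation}\label{eq:deriv}
 \partial_{ia}Q_tf=\frac Nt\Cov\big(f(X),X_{ia}\mid Y\big).
\end{equation}
Norms of functions of $Y$ are taken with respect to the law of $Y$, and we write $\cE_t$ for the corresponding Dirichlet form. We will need a theorem of Klartag and Putterman, which also plays a central role in \cite{KL22}.

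\begin{fact}[{\cite[Section 2]{KP23}}]\label{fact:kp}
Let $f$ be a real Lipschitz function on the support of $X$. The function $A(t)=\E(Q_tf)(Y)^2$, with $A(0)=\E f(X)^2$, is continuous and log-convex on $[0,\infty)$. For $t>0$,
\[
 -A'(t)=\tfrac1N\E|\nabla Q_tf(Y)|^2\le\tfrac1N\E|\nabla f(X)|^2 .
\]
\end{fact}

A sum of log-convex functions is log-convex. Summing over the real and imaginary parts of the entries therefore lifts Fact~\ref{fact:kp} to $A(t)=\|Q_tf\|_2^2$ for matrix valued $f\ne0$. Comparing the chord of $\log A$ over $[0,t]$ with its slopes at the two endpoints, we get
\begin{equation}\label{eq:chord}
 \frac{\cE_t(Q_tf)}{\|Q_tf\|_2^2}\ \le\ \frac1t\log\frac{\|f\|_2^2}{\|Q_tf\|_2^2}\ \le\ \frac{\cE(f)}{\|f\|_2^2}.
\end{equation}

\begin{lemma}\label{lem:mean}
Let $\sigma=(\sum_i\tr m_i^2)^{1/2}$. If $1\le t\le N^2$, then $\Pr[\sigma(Y)>Ct^{-1/2}]\le Ct^2/N^2$.
\end{lemma}

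\begin{proof}
By Fact~\ref{fact:kls}, $X$ has Poincar\'e constant at most $2\kappa/N$. Poincar\'e constants are subadditive under convolution, so $Y$ has constant at most $(2\kappa+t)/N$. For centered $f$, Fact~\ref{fact:kp} now gives $A'(t)\le-A(t)/(2\kappa+t)$, and hence $A(t)\le2\kappa A(0)/t$. We apply this to $X_i-\E X_i$. By \eqref{eq:setup} we have $\E\tr X_i^2\le2$ and $|\E X|^2\le2/N$, so
\[
 \E\sigma^2\le\frac2{N^2}+\frac{4r\kappa}t\le\frac Ct .
\]
Given $Y$, the density of $X$ is a log-concave function times a Gaussian density of covariance $\frac tN\mathrm{Id}$. Its covariance is therefore at most $\frac tN\mathrm{Id}$ \cite{BL76}. By \eqref{eq:deriv}, the map $m=(m_1,\dots,m_r)$ is $1$-Lipschitz. So $\sigma$ is $N^{-1/2}$-Lipschitz and $\Var\sigma\le(2\kappa+t)/N^2$. Chebyshev's inequality finishes the proof.
\end{proof}

The next lemma exploits equivariance. Define $\cD_i\varphi=\frac1N\sum_aT_a\,\partial_{ia}\varphi$. By \eqref{eq:deriv} and \eqref{eq:basis},
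\begin{equation}\label{eq:lower}
 t\,\cD_iQ_tf=Q_t(x_if)-m_i\,Q_tf .
\end{equation}
The operator $\cD_i$ is a finite-dimensional version of the partially traced free difference quotient, which is used to lower the degree of polynomials in \cite{MSW17}. The last term in the lemma is a crossing term, and we bound it by a partial transposition of the kind used in \cite{BKN26}.

\begin{lemma}\label{lem:rot}
Let $\varphi$ be smooth and equivariant, and bounded together with its first two derivatives. With respect to the law of $Y$,
\[
 \|\varphi\|_2^2\le\E|\tr\varphi|^2+\sum_i\Big(t\|\cD_i\varphi\|_2^2+K\|\varphi\|_2\|\cD_i\varphi\|_2\Big)
 +\|\sigma\varphi\|_2\,\cE_t(\varphi)^{1/2}+\frac tN\,\cE_t(\varphi).
\]
\end{lemma}

\begin{proof}
Differentiate $\varphi(UyU^*)=U\varphi(y)U^*$ along the one-parameter unitary group generated by $T_c$. This gives
\[
 \sum_{i,a}\Tr\big(T_c[y_i,T_a]\big)\,\partial_{ia}\varphi=[T_c,\varphi].
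\]
Multiply on the left by $T_c/N$ and sum over $c$. By \eqref{eq:basis} the result is
$\frac1N\sum_{i,a}[y_i,T_a]\,\partial_{ia}\varphi=\varphi-(\tr\varphi)I$. Therefore
\begin{equation}\label{eq:sumrule}
 \|\varphi\|_2^2-\E|\tr\varphi|^2=\frac1N\sum_{i,a}\E\tr\big(\varphi^*[Y_i,T_a]\,\partial_{ia}\varphi\big).
\end{equation}
We write $Y_i=(Y_i-m_i)+m_i$ and estimate the two parts separately.

Gaussian integration by parts gives $\E[(Y-m)_{ib}\,g(Y)]=\E[(Y-X)_{ib}\,g(Y)]=\frac tN\E\,\partial_{ib}g(Y)$. When we apply this to the first part, the second derivatives of $\varphi$ cancel, because $[T_b,T_a]$ is antisymmetric in $a$ and $b$. What remains is
\[
 \frac t{N^2}\sum_{i,a,b}\E\tr\big((\partial_{ib}\varphi)^*[T_b,T_a]\,\partial_{ia}\varphi\big)
 =t\sum_i\|\cD_i\varphi\|_2^2-\frac t{N^2}\sum_{i,a,b}\E\tr\big((\partial_{ib}\varphi)^*T_aT_b\,\partial_{ia}\varphi\big).
\]
The block matrix $W$ with blocks $W_{ba}=T_aT_b$ is unitary, since \eqref{eq:basis} gives
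\[
 (W^*W)_{a'a}=\sum_bT_bT_{a'}T_aT_b=\delta_{a'a}I .
\]
So the subtracted term has absolute value at most $\frac tN\cE_t(\varphi)$.

The second part of \eqref{eq:sumrule} equals
\[
 \sum_i\E\tr\big(\varphi^*m_i\,\cD_i\varphi\big)-\E\tr\Big(\varphi^*\sum_{i,a}\frac{T_am_i}{\sqrt N}\cdot\frac{\partial_{ia}\varphi}{\sqrt N}\Big).
\]
Since $\|m_i\|\le K$, the first term is at most $K\|\varphi\|_2\sum_i\|\cD_i\varphi\|_2$ in absolute value. The block row $(T_am_i/\sqrt N)_{i,a}$ has operator norm $\sigma$, because $\frac1N\sum_{i,a}T_am_i^2T_a=\sigma^2I$. By Cauchy--Schwarz, the second term is at most $\|\sigma\varphi\|_2\,\cE_t(\varphi)^{1/2}$ in absolute value.
\end{proof}

We can now extend Proposition~\ref{prop:mpi} beyond the spectral gap.

\begin{theorem}\label{thm:nash}
Let $X$ be a normalized log-concave ensemble and let $R\ge1$. Let $\psi$ be equivariant and Lipschitz, with $0\preceq\psi\preceq I$, $\|\psi\|_2^2\ge\frac1{2N}$ and $\cE(\psi)\le R\|\psi\|_2^2$. Then
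\[
 \E(\tr\psi)^2\ge e^{-CR^2}\,\E\tr\psi^2 .
\]
\end{theorem}

\begin{proof}
Put $S=4R$ and $t=C_0S$, where $C_0\ge1$ is a large constant depending on $r$. We always have $(\tr\psi)^2\ge\frac1N\tr\psi^2$. So we may assume that $N\ge e^{C_1R^2}$, where $C_1$ is as large as we like in terms of $r$ and $C_0$.

\emph{Truncation.} By Proposition~\ref{prop:bounded}, the convex invariant set $\{\max_i\|x_i\|\le K\}$ has probability at least $1-\frac1{4N}$. Conditioning $X$ on this set gives a log-concave ensemble. It multiplies the expectation of a nonnegative function by at most $2$, and it decreases $\|\psi\|_2^2$ by at most $\frac1{4N}\le\frac12\|\psi\|_2^2$. It therefore suffices to prove the conclusion for the conditioned ensemble, which we call $X$ from now on. It satisfies \eqref{eq:setup}, and
\[
 \|\psi\|_2^2\ge\frac1{4N},\qquad\cE(\psi)\le S\|\psi\|_2^2 .
\]

\emph{Doubling.} For a word $w=i_1\cdots i_k$ define $f_w(x)=K^{-k}x_{i_1}\cdots x_{i_k}\psi(x)$. On the support of $X$ these functions are Lipschitz and equivariant, and
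\[
 \|f_w\|\le1,\qquad|\tr f_w|\le\tr\psi,\qquad\|Q_tf_w\|_2\le\|f_w\|_2\le\|\psi\|_2 .
\]
Start from the empty word. By the second inequality in \eqref{eq:chord}, it satisfies $\|Q_tf_w\|_2^2\ge e^{-tS}\|\psi\|_2^2$. As long as some letter $i$ has $\|Q_tf_{iw}\|_2>2\|Q_tf_w\|_2$, replace $w$ by $iw$. The norm doubles at each step and never exceeds $\|\psi\|_2$, so this process stops. Let $f=f_w$ be the final function and let $\varphi=Q_tf$. Then
\begin{equation}\label{eq:stop}
 \|\varphi\|_2^2\ge e^{-tS}\|\psi\|_2^2\ge e^{-tS}\|f\|_2^2,\qquad
 \|Q_t(x_if)\|_2\le2K\|\varphi\|_2\quad\text{for all }i .
\end{equation}

\emph{Variance comparison.} We bound each term in Lemma~\ref{lem:rot}. By \eqref{eq:stop} and the first inequality in \eqref{eq:chord}, we have $\cE_t(\varphi)\le S\|\varphi\|_2^2$. By \eqref{eq:stop} and \eqref{eq:lower}, we have $\|\cD_i\varphi\|_2\le3K\|\varphi\|_2/t$. Since $\|\varphi\|\le1$ and $\sigma\le K\sqrt r$ everywhere, Lemma~\ref{lem:mean} gives
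\[
 \|\sigma\varphi\|_2^2\le\frac Ct\|\varphi\|_2^2+\frac{Ct^2}{N^2}.
\]
We know that $\|\varphi\|_2^2\ge e^{-tS}/(4N)$, so the last term is at most $\|\varphi\|_2^2/t$ when $C_1$ is large. Lemma~\ref{lem:rot} now reads
\[
 \|\varphi\|_2^2\le\E|\tr\varphi|^2+\Big(\frac{12rK^2}t+C\sqrt{\frac St}+\frac{tS}N\Big)\|\varphi\|_2^2,
\]
where $C$ does not depend on $C_0$ or $C_1$. Choose $C_0$, and then $C_1$, so that the bracket is at most $\frac12$. By Jensen's inequality and \eqref{eq:stop},
\[
 \E(\tr\psi)^2\ge\E|\tr f|^2\ge\E|\tr\varphi|^2\ge\tfrac12\|\varphi\|_2^2\ge\tfrac12e^{-16C_0R^2}\|\psi\|_2^2 .\qedhere
\]
\end{proof}

\subsection{Proofs of Theorems \ref{thm:edge} and \ref{thm:lc}}

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
By scaling we may take $L=1$. Let $\delta N$ be the left side of \eqref{eq:count}. If $N<\max(N_0,\varepsilon^{-12})$, the claim follows from $\delta\ge1/N$. Otherwise apply Lemma~\ref{lem:cut} with $h=\varepsilon$. The resulting function $\psi$ satisfies the hypotheses of Theorem~\ref{thm:nash} with $R=C\varepsilon^{-2}$. Comparing the upper and lower bounds on $\E(\tr\psi)^2$ gives \eqref{eq:count}.

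For \eqref{eq:moment}, apply \eqref{eq:count} to $(F^2)^{1/2}$, which is equivariant and $1$-Lipschitz. If $\lambda_k$ are its eigenvalues, then Jensen's inequality gives
\[
 \E\tr(F^2)^{p/2}\ge\frac1N\sum_k(\E\lambda_k)^p\ge e^{-C/\varepsilon^4}\big(\E\|F\|-\varepsilon\big)_+^p .
\]
Take $p$-th roots and set $\varepsilon=p^{-1/5}$.
\end{proof}

To apply this theorem we have to normalize a given ensemble. We use Borell's lemma \cite{Bor74}: every $L^p$ norm of a seminorm of a log-concave vector is at most a constant, depending only on $p$, times its $\frac23$-quantile.

\begin{lemma}\label{lem:normalize}
Let $X^N$ be log-concave ensembles such that $\Pr[\sum_i\tr(X_i^N)^2\le M]\to1$ for some $M$. Let $g_1,\dots,g_r$ be independent standard Gaussians, independent of $X^N$, and put
\[
 Z_i^N=X_i^N-(\tr X_i^N)I+\frac{g_i}NI .
\]
There are constants $c,K_1>0$ such that $cZ^N$ is a normalized log-concave ensemble for large $N$, and $\Pr[\max_i\|X^N_i\|\le K_1]\to1$. Moreover $\limsup_N\E\|X_i^N\|^p<\infty$ for every $p$.
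\end{lemma}

\begin{proof}
We drop the index $N$. By Borell's lemma, $\E\tr X_i^2\le M'$ for some $M'$ and all large $N$. The tuple of traceless parts $X_i-(\tr X_i)I$ is a marginal of $X$, so it has a log-concave density on the traceless tuples. By invariance it is centered. Hence $Z$ is a centered log-concave ensemble. The unitary group acts irreducibly on traceless Hermitian matrices, so the covariance of the traceless part of $X_i$ is a multiple of the identity. That multiple is at most $M'N/(N^2-1)\le2M'/N$. By Cauchy--Schwarz, $\Cov(Z)\preceq\frac1N\max(2rM',1)\,\mathrm{Id}$. The other claims follow from Proposition~\ref{prop:bounded}, the bound $|\tr X_i|\le(\tr X_i^2)^{1/2}$ and Borell's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lc}]
Weak convergence implies the hypothesis of Lemma~\ref{lem:normalize}. In particular $\|P\|_\tau<\infty$ for every $P$. Let $a_i=\tau(x_i)$, so that $\|X_i^N-Z_i^N-a_iI\|\to0$ in probability. Let $\chi$ be the nearest point projection of $\mathbb R$ onto $[-K_1,K_1]$, and define
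\[
 F(z)=(P^*P)\big(\chi(z_1+a_1I),\dots,\chi(z_r+a_rI)\big).
\]
This function is equivariant and positive semidefinite. Its operator norm and its Lipschitz constant are bounded independently of $N$. Also $\|F(Z^N)-(P^*P)(X^N)\|\to0$ in probability. By bounded convergence, for each integer $p\ge1$,
\[
 \E\tr F(Z^N)^p\to\tau\big((P^*P)^p\big)\le\|P\|_\tau^{2p}.
\]
Apply \eqref{eq:moment} to the ensemble $cZ^N$ and the function $F(\cdot/c)$. Letting $N\to\infty$ and then $p\to\infty$ gives $\limsup_N\E\|F(Z^N)\|\le\|P\|_\tau^2$. By \eqref{eq:conc}, it follows that $\|P(X^N)\|\le\|P\|_\tau+o(1)$ in probability. The matching lower bound follows from weak convergence, since $\|P(X^N)\|^{2p}\ge\tr(P^*P)^p(X^N)$ for every $p$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:convex}}

By Theorem~\ref{thm:lc} we only need weak convergence. Since we do not assume uniform convexity, we include a proof. It follows the dynamical approach of \cite{GS09,Jek20}. In this subsection constants may depend on $V,c_0,c_1$ but not on $N$. We write $|x|_N=|x|/\sqrt N$, with inner product $\langle\cdot,\cdot\rangle_N$. Let $d\ge2$ be the degree of $V$, and let $\xi=\nabla\Tr V$, which is a tuple of noncommutative polynomials independent of $N$.

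\emph{A priori bounds.} Let $H=N\Tr V$ and $n=rN^2$. Convexity gives $H(x/2)\le\frac12(H(x)+H(0))$, so
\[
 \int e^{-H/2}\le2^ne^{H(0)/2}\int e^{-H}.
\]
By Markov's inequality, $\Pr[H(X^N)>H(0)+2n]\le(2/e)^n$. The lower bound on $\tr V$ now shows that Lemma~\ref{lem:normalize} applies. Let $B=\{\max_i\|x_i\|\le K_1\}$, and let $\Pi$ apply the function $\chi$ above to each matrix of a tuple. It is a $1$-Lipschitz projection onto $B$.

\emph{Strict monotonicity.} We claim that there is $c>0$ with
\begin{equation}\label{eq:mono}
 \langle\xi(y)-\xi(x),y-x\rangle_N\ge c\,|y-x|_N^d\qquad(x,y\in B).
\end{equation}
For $x\neq y$, let $u(s)=\tr V(x+s(y-x))$. The lower bound on $\tr V$ gives
\[
 u(s)+u(-s)-2u(0)\ge2c_0s^2|y-x|_N^2-C .
\]
The right side is at least $1$ at $s_0=C'/|y-x|_N$ for a large constant $C'$, and we may take $s_0\ge1$. Now $u''$ is a nonnegative polynomial of degree at most $d-2$. By equivalence of norms on polynomials of bounded degree,
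\[
 1\le s_0^2\max_{|s|\le s_0}u''(s)\le Cs_0^d\int_0^1u''(s)\,ds .
\]
The integral is the left side of \eqref{eq:mono}, which proves the claim.

Let $L$ be a Lipschitz constant for $\xi$ on $B$, independent of $N$. Fix $0<\varepsilon<1$, put $b=c\varepsilon^{d-2}/2$, and let $0<\eta\le\min(1,1/b,b/L^2)$. Define $T(x)=x-\eta\xi(x)$. For $x,y\in B$ and $e=|x-y|_N$, \eqref{eq:mono} gives $|T(x)-T(y)|_N^2\le(1+\eta b)e^2-2\eta ce^d$. Treating the cases $e\ge\varepsilon$ and $e<\varepsilon$ separately, we obtain
\begin{equation}\label{eq:contract}
 |T(x)-T(y)|_N\le(1-\eta b)|x-y|_N+2\eta b\varepsilon .
\end{equation}

\emph{Approximation by functions of GUE matrices.} Let $X(s)$ be the stationary solution of $dX=-\xi(X)\,ds+\sqrt2\,d\beta$, where $\beta$ is a Brownian motion on $\HH_N^r$ with covariance $\frac sN\mathrm{Id}$ at time $s$. Each $X(s)$ has the law of $X^N$. We can write
\[
 X((j+1)\eta)=T\big(\Pi X(j\eta)\big)+\sqrt{2\eta}\,G_j+\rho_j,
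\]
where the $G_j$ are independent GUE tuples and
\[
 \rho_j=X(j\eta)-\Pi X(j\eta)-\int_{j\eta}^{(j+1)\eta}\big(\xi(X(s))-\xi(\Pi X(j\eta))\big)\,ds .
\]
By Lemma~\ref{lem:normalize}, $X(j\eta)\in B$ with probability $1-o(1)$, and the operator norms of the matrices have bounded moments of all orders. This gives $\E|X(s)-X(0)|_N^2\le Cs$ for $s\le1$. By Cauchy--Schwarz we then get $\E|\rho_j|_N\le C\eta^{3/2}+o(1)$ as $N\to\infty$.

Define $W_0=0$ and $W_{j+1}=\Pi(T(W_j)+\sqrt{2\eta}\,G_j)$. Iterating \eqref{eq:contract} gives
\[
 \limsup_N\E|\Pi X(j\eta)-W_j|_N\le C(1-\eta b)^j+2\varepsilon+C\sqrt\eta/b .
\]
Choose $\eta$ and then $j$ so that the right side is at most $3\varepsilon$. The tuple $W_j$ is built from finitely many GUE matrices using polynomials and the continuous function $\chi$. GUE matrices have norm at most $3$ with probability $1-o(1)$, so we can approximate $\chi$ by polynomials. Voiculescu's theorem \cite{Voi91} then shows that $\tr P(W_j)$ converges in probability to a constant $\tau_\varepsilon(P)$. On $B$, the function $\tr P$ is bounded and Lipschitz for $|\cdot|_N$, uniformly in $N$. Hence
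\[
 \limsup_N\E\big|\tr P(\Pi X^N)-\tau_\varepsilon(P)\big|\le C_P\,\varepsilon .
\]
It follows that $\tau_\varepsilon(P)$ has a limit as $\varepsilon\to0$, and that $\tr P(X^N)$ converges to this limit in probability. This completes the proof. \qed

\section{Comparison with \texorpdfstring{\cite{GS09}}{[GS09]}}\label{sec:compare}

Guionnet and Shlyakhtenko assume that the gradient $\xi$ satisfies the operator inequality
\begin{equation}\label{eq:gs}
 \sum_i\operatorname{Re}\big[(\xi_i(x)-\xi_i(y))(x_i-y_i)\big]\succeq c\sum_i(x_i-y_i)^2,\qquad c>0,
\end{equation}
on a sufficiently large ball in operator norm, where $\operatorname{Re}A=\frac12(A+A^*)$. The Langevin dynamics then contracts in operator norm, and strong convergence is inherited from \cite{HT05}. The transport results of \cite{DGS21} use another strengthened notion of convexity, and the strong convergence theorem of \cite{JNP26} assumes bounds on the second derivative of the potential. Under these hypotheses one obtains information that our method does not give, such as exactness of the limiting $C^*$-algebra or expansions in powers of $1/N$.

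Theorem~\ref{thm:convex} asks only for confinement and for the trace of \eqref{eq:gs} with $c=0$. The two conditions already differ for quartic terms. The derivative of $x\mapsto x^3$ at $\operatorname{diag}(1,0)$ sends
\[
 A=\begin{pmatrix}0&1\\1&4\end{pmatrix}\quad\text{to}\quad A'=\begin{pmatrix}0&1\\1&0\end{pmatrix},
 \qquad\text{and}\qquad\operatorname{Re}(A'A)=\begin{pmatrix}1&2\\2&1\end{pmatrix}
\]
is indefinite, although $\Tr x^4$ is convex. For example, Theorem~\ref{thm:convex} covers $V=x_1^4+x_2^4+g(x_1+x_2)^{2k}$ for all $g\ge0$ and $k\ge1$. Theorems~\ref{thm:lc} and \ref{thm:edge} also cover ensembles with no polynomial potential, such as uniform distributions on invariant convex bodies.

Neither hypothesis in the definition of a log-concave ensemble can be dropped. If $G$ is a GUE matrix and $v$ is a unit vector, then $G+2vv^*$ converges weakly to the semicircle law on $[-2,2]$ and has an outlier near $5/2$ \cite{Pec06}. For fixed $v$ this model is log-concave but not invariant. For a uniformly random $v$ it is invariant and has Poincar\'e constant $O(1/N)$. So a spectral gap and invariance, which suffice for the argument of Proposition~\ref{prop:bounded}, do not suffice for Theorem~\ref{thm:nash}.

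Finally, Fact~\ref{fact:kls} comes from very recent preprints. If the density of $X$ is $e^{-cN|x|^2}$ times a log-concave function, with $c>0$ fixed, then every use of it can be replaced by the Brascamp--Lieb inequality \cite{BL76}. The uniformly convex case of our theorems is therefore independent of the KLS theorem. In that case Proposition~\ref{prop:bounded} is essentially known \cite{GMS06}.

\section{Conclusion and Open Questions}

We have shown that the matrix valued Poincar\'e method of \cite{Kat20,ABY20}, combined with log-concavity and unitary invariance, determines operator norms up to a factor $1+o(1)$. This gives strong convergence for convex multi-matrix models. In particular, the $C^*$-algebras generated by their limiting laws have finite-dimensional approximations in norm, that is, they are MF.

Several questions remain. The bound $e^{-C/\varepsilon^4}$ in Theorem~\ref{thm:edge} is probably far from optimal. For a GUE matrix the fraction is of order $\varepsilon^{3/2}$, and a polynomial bound in general would give \eqref{eq:moment} a much better rate. We have not treated ensembles that are only orthogonally invariant, for which Lemma~\ref{lem:rot} would have to be modified. It would also be interesting to find a substitute for Fact~\ref{fact:kp} on products of unitary groups, with a view to lattice Yang--Mills measures at strong coupling.

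\end{document}
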